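\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\tmix}{t_{\rm mix}}

\title{Mixing time and current of the exclusion process \\ in a random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In a transient one-dimensional random environment, rare stretches with a reversed drift form barriers whose heights are governed by a Kesten exponent $\lambda$. It is shown that the exclusion process with $k\leq N/2$ particles on $N$ sites of such an environment mixes in a time of order $N^{\max(1,1/\lambda)}+kN^{1/(2\lambda)}$. This holds up to constants for finite $\lambda\neq 1$ and up to a factor $N^{o(1)}$ otherwise, and proves a conjecture of Lacoin and Yang. The stationary current through $N$ sites is shown to be of order $N^{-1/(2\lambda)}$. The proof turns two linear inequalities for the Hopf-Cole transform into a random recursion of Dyson-Schmidt type, with the current in the role of the energy, and controls its passages by optional stopping.
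\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Context and main result}

The exclusion process with quenched random jump rates is a basic model for transport through a disordered channel. If the local bias fluctuates in sign, the transport is limited by rare regions in which it opposes the mean drift. For a single particle, the effect of these barriers has long been understood \cite{KKS}. When many particles are present, a barrier partly fills up and becomes much easier to cross. It was known that this mechanism imposes an upper limit on the flow \cite{LY}. The contribution of this work is to show that the interacting system attains that limit.

\vspace{.2cm}

Let us describe the model. The environment is an i.i.d. sequence $(\omega_x)_{x\in\mathbb{Z}}$ with law $\PP$ and expectation $\EE$. Set $\rho_x=(1-\omega_x)/\omega_x$ and let $\rho$ denote a generic copy of this variable.

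\vspace{.2cm}

\noindent {\bf Hypothesis:} {\it There is $\alpha\in(0,\frac12)$ with $\omega_x\in[\alpha,1-\alpha]$ almost surely, and $\EE(\log\rho)<0$.}

\vspace{.2cm}

\noindent If $\PP(\rho>1)>0$, let $\lambda$ be the unique positive solution of $\EE(\rho^\lambda)=1$. Otherwise set $\lambda=\infty$. Now place $k$ particles on $\{1,\ldots,N\}$, at most one on each site. A particle at $x$ attempts to jump to $x+1$ at rate $\omega_x$ and to $x-1$ at rate $1-\omega_x$. An attempt is suppressed if its target is occupied or lies outside of the segment. For a fixed environment this defines an irreducible Markov process $\eta(t)\in\{0,1\}^N$ with law $\bP$, expectation $\bE$ and stationary distribution $\pi$. Its mixing time is
$$
\tmix(N,k)
\;:=\;
\inf\Big\{t\geq 0\,:\,\max_{\eta(0)}\,\big\|\bP(\eta(t)\in\cdot)-\pi\big\|_{\rm TV}\leq\tfrac14\Big\}\,.
$$
For positive quantities depending on $N$ and possibly on $k$ and the environment, $A\lesssim B$ means that for every $\epsilon>0$ there is a constant $C$ such that $\PP(A\leq CB)\geq 1-\epsilon$ for all $N\geq C$, uniformly in $1\leq k\leq N/2$. If also $B\lesssim A$, this is written $A\asymp B$. Finally set
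$$
\mathcal{T}_\nu(N,k)\;:=\;N^{\max(1,\frac1\nu)}\,+\,k\,N^{\frac{1}{2\nu}}\,,
\qquad \nu\in(0,\infty]\,.
$$

\begin{theorem}
\label{theo:mix}
If $\lambda\notin\{1,\infty\}$, then
\begin{equation}
\label{eq:main}
\tmix(N,k)\;\asymp\;N^{\max(1,\frac1\lambda)}\,+\,k\,N^{\frac{1}{2\lambda}}\,.
\end{equation}
If $\lambda\in\{1,\infty\}$, then $\mathcal{T}_\lambda\lesssim\tmix\lesssim\mathcal{T}_\nu$ for every $\nu\in(0,\lambda)\setminus\{1\}$. In particular, for all $\lambda$ and for $k=N^{\beta+o(1)}\leq N/2$ with $\beta\in[0,1]$, one has in probability
\begin{equation}
\label{eq:conj}
\lim_{N\to\infty}\;\frac{\log\tmix(N,k)}{\log N}
\;=\;
\max\Big(1\,,\;\frac1\lambda\,,\;\beta+\frac{1}{2\lambda}\Big)\,.
\end{equation}
\end{theorem}

The same arguments determine two currents. For the first one, let us open the segment: particles enter at site $1$ at rate $\omega_0$ when it is empty, and they leave from site $N$ at rate $\omega_N$. Let $\mathcal{J}_N$ be the mean number of particles leaving per unit time in the stationary state. For the second one, the process is run on $\mathbb{Z}$ with exactly the sites $x\leq 0$ occupied initially. Let $Q(t)$ be the $\bE$-expectation of the number of particles on the sites $x>0$ at time $t$.

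\begin{theorem}
\label{theo:current}
For every $\lambda<\infty$, as $N\to\infty$ and $t\to\infty$ respectively,
$$
\mathcal{J}_N\;\asymp\;N^{-\frac{1}{2\lambda}}\,,
\qquad
Q(t)\;\asymp\;t^{\frac{2\lambda}{2\lambda+1}}\,.
$$
\end{theorem}

Let us place these results in the literature. In a homogeneous environment the mixing time is of order $N$ \cite{BBHM} and there is cutoff \cite{LL}. For one particle in a random environment, the mixing time was determined by Gantert and Kochler \cite{GK}. Schmid \cite{Sch} began the study of the many-particle problem in the ballistic regime. The closest earlier work is that of Lacoin and Yang \cite{LY}. Under the above Hypothesis, they proved the lower bound in \eqref{eq:conj} and an upper bound $N^{C+o(1)}$ with a non-matching constant $C$ depending on the law of the environment. They conjectured that their lower bound is sharp, which is the statement \eqref{eq:conj}. To my knowledge, no matching upper bound has been obtained since. The estimate \eqref{eq:main} goes beyond the conjecture, as it leaves no sub-polynomial corrections on either side. In the physics literature, the limitation of the current by half-filled barriers was discussed by Tripathy and Barma \cite{TB}. Harris and Stinchcombe \cite{HS} analyzed the mean-field equations as a random map for the densities, and the decay $N^{-1/(2\lambda)}$ of the current was predicted by Juh\'asz, Santen and Igl\'oi \cite{JSI1,JSI2}. These works are not rigorous.

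\vspace{.2cm}

The method is borrowed from a different subject. De~Moor, Sadel and Schulz-Baldes \cite{DSS} compute the density of states of a random chiral Hamiltonian near zero energy. At a small energy $\epsilon$, the logarithm of their Dyson-Schmidt variable follows a biased random walk between $\log\epsilon$ and $-\log\epsilon$, and the frequency of its passages through this interval is found by renewal arguments and optional stopping for an exponential martingale. Here a current $J$ replaces the energy, and the odds for a site to be occupied replace the Dyson-Schmidt variable. The current can be sustained as long as these odds make no passage from $J$ to $1/J$. Such passages occur with frequency $J^{2\lambda}$, which explains the scale $N^{-1/(2\lambda)}$.

\vspace{.1cm}

Three further steps are needed to make this a proof. First, the densities of the exclusion process obey no closed equation. It is replaced by a pair of linear inequalities, one adapted to dilute regions and one to dense regions, and the recursion switches between them. Second, the switch causes an error of order one halfway through each passage. This error is shown to cost only a constant factor in probability, and a corrected version of the exponential martingale absorbs the remaining nonlinear terms without loss in the exponent. Third, a profile carrying the largest possible current leaves many particles behind the barriers. They are released by a decreasing sequence of currents. The lower bounds on $\tmix$ rest on the mechanisms identified in \cite{LY}, and are proved again here in order to have them up to constants.

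\vspace{.2cm}

Some questions are left open. At $\lambda=1$ the natural guess is $\tmix\asymp N\log N+k\sqrt{N}$, and Theorem~\ref{theo:mix} confirms this only up to $N^{o(1)}$. The recurrent case $\EE(\log\rho)=0$ is not treated, and neither are cutoff or limit laws for the ratios in \eqref{eq:main} and Theorem~\ref{theo:current}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Height functions and linear inequalities}
\label{sec:height}

The bond between the sites $x$ and $x+1$ is labelled by $x$. Its rates for jumps to the right and to the left, and their ratio, are
$$
p_x\;:=\;\omega_x\,,\qquad q_x\;:=\;1-\omega_{x+1}\,,\qquad \kappa_x\;:=\;\frac{q_x}{p_x}\,.
$$
Let $\omega_+$ be the essential supremum of $\omega_x$ and set $w:=(1-\omega_+)/\omega_+$ and $u:=1-w$. By the Hypothesis, $\alpha\leq w<1$ and almost surely
\begin{equation}
\label{eq:kappa}
w\;\leq\;\kappa_x\;\leq\;\alpha^{-1}\,.
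\end{equation}
Both the lower bound and the fact that it is the best possible one will be used.

\vspace{.2cm}

The height function $h_x=\sum_{y>x}\eta_y$, $0\leq x\leq N$, satisfies $h_0=k$ and $h_N=0$. The process can be realized by attaching to each bond $x$ a right and a left Poisson clock of rates $p_x$ and $q_x$. Their rings act as
\begin{equation}
\label{eq:clocks}
h_x\;\mapsto\;\min(h_{x-1},h_{x+1}+1)\,,
\qquad
h_x\;\mapsto\;\max(h_{x+1},h_{x-1}-1)\,,
\end{equation}
respectively. These maps preserve the pointwise order and commute with the addition of constants. The object to be estimated is the averaged Hopf-Cole transform
$$
z_x(t)\;:=\;\bE\big(w^{h_x(t)}\big)\,.
$$
For constant rates it solves a linear equation. This is due to G\"artner \cite{Gar} and was applied to mixing times in \cite{LL}. For random rates, the equation survives in the form of two inequalities involving
\begin{align*}
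L^0_xz&\;:=\;p_x(z_{x-1}-z_x)\,+\,q_x(z_{x+1}-z_x)\,,
\\
L^1_xz&\;:=\;q_x(w^{-1}z_{x-1}-z_x)\,+\,p_x(wz_{x+1}-z_x)\,.
\end{align*}

\begin{lemma}
\label{lem:ineq}
For every initial configuration and $1\leq x\leq N-1$, one has $\partial_tz_x\leq\min(L^0_xz,L^1_xz)$.
\end{lemma}

\noindent {\bf Proof.} Let $\mathcal{L}$ be the generator and $Z_x=w^{h_x}$, so that $Z_{x-1}=w^{\eta_x}Z_x$ and $Z_{x+1}=w^{-\eta_{x+1}}Z_x$. Put $d_x=u(q_x/w-p_x)$, which is non-negative by \eqref{eq:kappa}. After division by $Z_x$, the four possible local configurations give
$$
\begin{array}{c|cccc}
(\eta_x,\eta_{x+1}) & (0,0) & (1,0) & (0,1) & (1,1)\\ \hline
\mathcal{L}Z_x & 0 & -up_x & uq_x/w & 0\\
L^0_xZ & 0 & -up_x & uq_x/w & d_x\\
L^1_xZ & d_x & -up_x & uq_x/w & 0
\end{array}
$$
Thus $\mathcal{L}Z_x\leq L^i_xZ$ for $i=0,1$, and taking expectations concludes the proof.
\hfill $\square$

\vspace{.2cm}

The off-diagonal coefficients of $L^0$ and $L^1$ are positive. Hence the usual comparison principle holds for any choice of indices $i(x)\in\{0,1\}$: if $\partial_t\bar z_x\geq L_x^{i(x)}\bar z$ for $1\leq x\leq N-1$, and if $\bar z\geq z$ holds at some time $t_0$ and at the end points $x=0,N$ for all later times, then $\bar z\geq z$ for all $t\geq t_0$. The task is to choose $i(x)$, depending on the environment, so that there is a rapidly decaying $\bar z$.

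%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Dyson-Schmidt variables and comparison profiles}
\label{sec:DS}

Positive numbers $Y_1,\ldots,Y_N$ determine a profile $\psi_0,\ldots,\psi_N$, up to a factor, through
\begin{equation}
\label{eq:profile}
\frac{\psi_x}{\psi_{x-1}}\;=\;\frac{1+Y_x}{1+wY_x}\,.
\end{equation}
Substituting this into the definition of $L^i$ gives $L^i_x\psi=-u\,j^i_x(Y_x,Y_{x+1})\,\psi_x$ with
\begin{equation}
\label{eq:j}
j^0_x(Y,Y')\;=\;\frac{p_xY}{1+Y}-\frac{q_xY'}{1+wY'}\,,
\qquad
j^1_x(Y,Y')\;=\;\frac{p_x}{1+wY'}-\frac{q_x}{w(1+Y)}\,.
\end{equation}
One may think of $Y_x$ as the occupation odds of site $x$, and of $j_x^i$ as a guaranteed current across the bond $x$. Particles and holes are exchanged by $\widehat{Y}=1/(wY)$, and one checks that
\begin{equation}
\label{eq:mirror}
j^i_x(Y,Y')\;=\;j^{1-i}_x(\widehat{Y}',\widehat{Y})\,.
\end{equation}
Each equation $j^i_x(Y,Y')=J$ expresses $Y$ as a M\"obius transformation of $Y'$. The following polynomial bounds on these transformations will be sufficient. Set $C_1:=5\alpha^{-3}$.

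\begin{lemma}
\label{lem:maps}
Let $0\leq J\leq\alpha/4$ and $Y'>0$.

\noindent {\rm (i)} If $Y'\leq\alpha/4$ and $Y\geq\kappa_xY'+C_1(J+Y'^2)$, then $j^0_x(Y,Y')\geq J$.

\noindent {\rm (ii)} If $J(1+Y')\leq\alpha/2$ and $Y\geq\kappa_xY'+\kappa_x/w-1+C_1J(1+Y')^2$, then $j^1_x(Y,Y')\geq J$.
\end{lemma}

\noindent {\bf Proof.} For (i), put $r=\kappa_xY'+J/p_x\leq(Y'+J)/\alpha\leq\frac12$. It is enough that $Y/(1+Y)\geq r$, and this follows from $r/(1-r)\leq r+2r^2\leq\kappa_xY'+C_1(J+Y'^2)$. For (ii), put $r=J(1+wY')/p_x\leq\frac12$. The claim is equivalent to $1+Y\geq\frac{\kappa_x}{w}\frac{1+wY'}{1-r}$. As $(1-r)^{-1}\leq 1+2r$, the r.h.s. is at most $\kappa_x/w+\kappa_xY'+2\alpha^{-3}J(1+Y')^2$.
\hfill $\square$

\vspace{.2cm}

Now fix a site $m$. Starting from it, the recursion will be run to the left for the particles and to the right for the holes. Both cases are covered by the notations
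$$
\begin{array}{llll}
\mbox{to the left:} & \varkappa_n=\kappa_{m-n}\,, & \varrho_n=\rho_{m-n}\,, & b_n=1-\omega_{m-n}\,,\\[.1cm]
\mbox{to the right:} & \varkappa_n=\kappa_{m+n-1}\,, & \varrho_n=\rho_{m+n}\,, & b_n=1/\omega_{m+n}\,.
\end{array}
$$
Let $\mathcal{F}_n$ be generated by $\omega_m,\omega_{m\mp1},\ldots,\omega_{m\mp n}$, with the sign given by the direction. Then $\varrho_n$ is independent of $\mathcal{F}_{n-1}$, the variable $b_n\in[\alpha,\alpha^{-1}]$ is $\mathcal{F}_n$-measurable, and
\begin{equation}
\label{eq:cobound}
\varkappa_n\;=\;\varrho_n\,\frac{b_{n-1}}{b_n}\,,\qquad \frac{b_n}{b_{n-1}}\;\leq\;\frac1\alpha\,.
\end{equation}
For a threshold $\delta\leq\alpha/4$ and a current $0<J\leq\alpha/4$, the Dyson-Schmidt variables are defined by $y_0=w^{-1/2}$ and
\begin{equation}
\label{eq:chain}
y_n\;=\;
\begin{cases}
\varkappa_ny_{n-1}+C_1(J+y_{n-1}^2)\,, & y_{n-1}\leq\delta\,,\\[.1cm]
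\varkappa_ny_{n-1}+\varkappa_n/w-1+C_1J(1+y_{n-1})^2\,, & \delta<y_{n-1}\leq\delta/J\,.
\end{cases}
\end{equation}
At the first time with $y_n>\delta/J$, the chain is stopped and said to {\it escape}. A second sequence $y^0_n$ starts from $y_0^0=w^{-1/2}$ and uses at each step the same line of \eqref{eq:chain} as $y_n$ does, but with $J$ replaced by $0$ and $y_{n-1}$ by $y_{n-1}^0$ in the formula. By induction, $0<y_n^0\leq y_n$. With sums running over the times $0\leq n\leq N$ before escape, set
$$
M(J)\;:=\;\sum_n\min(1,y_n)\,,
\qquad
M^0(J)\;:=\;\sum_n\min(1,y^0_n)\,.
$$
These measure the mass stored in a profile carrying the current $J$, and the part of this mass that is held back by the barriers. The next result contains all the information on the environment that is needed for the upper bound on $\tmix$. It is proved in Section~\ref{sec:passage}.

\begin{proposition}
\label{prop:chain}
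Let $\nu\in(0,\infty)$ satisfy $\EE(\rho^\nu)\leq1$. There are $\delta,J_*\in(0,\alpha/4]$ and $C<\infty$, depending only on $\nu$ and the law of the environment, such that for both directions and all $N^{-1/\nu}\leq J\leq J_*$ the following holds.

\noindent {\rm (i)} $\PP(\max_{n\leq N}y_n>v)\leq CNJ^\nu v^{-\nu}$ for $1\leq v\leq\delta/J$. In particular, the probability to escape up to time $N$ is at most $CNJ^{2\nu}$.

\noindent {\rm (ii)} $\EE(M^0(J))\leq CNJ^\nu$.

\noindent {\rm (iii)} If $\nu\neq1$, then $\EE(M(J))\leq CNJ^{\min(1,\nu)}$.
\end{proposition}

Let us convert the chains into comparison profiles. For $k$ particles on $N$ sites, choose $m=N-k$. The configuration $\eta^*$ with all particles packed to the right has the Hopf-Cole transform $Z^*_x=w^{\min(k,N-x)}$. A current $J$ will be called {\it admissible} if neither the left nor the right chain escapes up to time $N$. Write $\overline{M}(J)$ and $\overline{M}{}^0(J)$ for the sums of the contributions of both chains, and set $C_2:=\max(1,|\log w|)$.

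\begin{lemma}
\label{lem:profiles}
If $J$ is admissible, there are indices $i(x)\in\{0,1\}$ and functions $\psi,g$ on $\{0,\ldots,N\}$ such that $L^{i(x)}_x\psi\leq-uJ\psi_x$ and $L^{i(x)}_xg\leq0$ for $1\leq x\leq N-1$, and
$$
Z^*\;\leq\;\psi\;\leq\;e^{C_2\overline{M}(J)}\,Z^*\,,
\qquad
Z^*\;\leq\;g\;\leq\;e^{C_2\overline{M}{}^0(J)}\,Z^*\,.
$$
\end{lemma}

\noindent {\bf Proof.} Put $Y_{m-n}=y_n$ using the left chain and $\widehat{Y}_{m+n}=y_n$ using the right chain. Both prescriptions give $Y_m=w^{-1/2}$. For $x<m$, set $i(x)=0$ if the step across the bond $x$ uses the first line of \eqref{eq:chain}, and $i(x)=1$ otherwise. For $x\geq m$, make the opposite assignment. Lemma~\ref{lem:maps} and \eqref{eq:mirror} imply $j_x^{i(x)}(Y_x,Y_{x+1})\geq J$ on every bond. Hence the profile \eqref{eq:profile} satisfies the first inequality. Furthermore,
$$
\frac{\psi_x/Z^*_x}{\psi_{x-1}/Z^*_{x-1}}\;=\;\frac{1+Y_x}{1+wY_x}\quad(x\leq m)\,,
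\qquad
\frac{\psi_x/Z^*_x}{\psi_{x-1}/Z^*_{x-1}}\;=\;\frac{1+w\widehat{Y}_x}{1+\widehat{Y}_x}\quad(x>m)\,.
$$
Since $0\leq\log\frac{1+y}{1+wy}\leq C_2\min(1,y)$, the total variation of $\log(\psi/Z^*)$ is at most $C_2\overline{M}(J)$. It remains to normalize $\psi$ by $\min_x\psi_x/Z_x^*=1$. The function $g$ is built in the same way from $y^0_n$, using Lemma~\ref{lem:maps} with $J=0$. It has the same indices $i(x)$.
\hfill $\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Passages of the Dyson-Schmidt variables}
\label{sec:passage}

This section proves Proposition~\ref{prop:chain}. The letters $c$ and $C$ denote positive constants that do not depend on $J$ and $N$. Fix $s\in(0,\min(1,\nu))$, with $s\leq|\nu-1|$ if $\nu\neq1$. The map $t\mapsto\EE(\rho^t)$ is strictly convex, so that $\EE(\rho^t)<1$ for $0<t<\nu$. If $\EE(\rho^\nu)=1$, it also follows that $\EE(\rho^{\nu+s})>1$.

\vspace{.2cm}

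The two lines of \eqref{eq:chain} have the same structure on different scales. Set $(l,U)=(J,1)$ for the first line and $(l,U)=(1,1/J)$ for the second. By \eqref{eq:cobound}, the variable $X_n:=b_ny_n$ satisfies in both cases
\begin{equation}
\label{eq:X}
X_n\;=\;\varrho_nX_{n-1}+\Delta_n\,,
\qquad
0\;\leq\;\Delta_n\;\leq\;C\big(l+X_{n-1}^2/U\big)\,,
\end{equation}
with $C$ independent of $\delta$. Thus $\log X_n$ is close to a random walk with negative drift when $l\ll X_n\ll U$. In \cite{DSS}, perturbations of this type are dominated by a small additional drift, which slightly changes the exponent. Here they are absorbed by two correction terms in the martingale, in the manner of the Lyapunov function method.

\begin{lemma}
\label{lem:mart}
There are $K\geq2/w$ and $C<\infty$ such that the following holds for all $\delta\leq1/K$. Let $\mathcal{I}$ be one of the intervals $[KJ,\delta]$ and $[K,\delta/J]$, with the corresponding pair $(l,U)$. Let $\sigma$ be a stopping time and $\tau$ the first time $n\geq\sigma$ with $y_n\notin\mathcal{I}$. On the event $y_\sigma\in\mathcal{I}$, one has for all $v>0$
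\begin{align}
\PP\Big(\sup_{\sigma\leq n\leq\tau}y_n>v\;\Big|\;\mathcal{F}_\sigma\Big)&\;\leq\;C\,(y_\sigma/v)^\nu\,,
\label{eq:max}\\
\EE\Big(\sum_{\sigma\leq n<\tau}y_n^\nu\big((l/y_n)^s+(y_n/U)^s\big)\;\Big|\;\mathcal{F}_\sigma\Big)&\;\leq\;C\,y_\sigma^\nu\,.
\label{eq:occ}
\end{align}
\end{lemma}

\noindent {\bf Proof.} Set $\theta=1$ if $\EE(\rho^\nu)=1$ and $\theta=0$ otherwise, and introduce
$$
F(X)\;=\;X^\nu\big(1+(l/X)^s-\theta(X/U)^s\big)\,,
\qquad
D(X)\;=\;X^\nu\big((l/X)^s+(X/U)^s\big)\,.
$$
Suppose $y_{n-1}\in\mathcal{I}\subset[Kl,U/K]$. By \eqref{eq:X}, the numbers $X_{n-1}$, $\varrho_nX_{n-1}$ and $X_n$ are comparable to each other and lie in $[Kl/C,CU/K]$, with constants independent of $K\geq1$. For large $K$, one has on this interval $\frac12X^\nu\leq F(X)\leq2X^\nu$ and $|F'(X)|\leq CX^{\nu-1}$. With $X=X_{n-1}$, it follows that
$$
|F(X_n)-F(\varrho_nX)|\;\leq\;CX^\nu\big(l/X+X/U\big)\;\leq\;CK^{s-1}D(X)\,.
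$$
On the other hand,
$$
\frac{\EE(F(\rho X))-F(X)}{X^\nu}\;=\;-\big(1-\EE(\rho^\nu)\big)-\big(1-\EE(\rho^{\nu-s})\big)\Big(\frac lX\Big)^s-\theta\big(\EE(\rho^{\nu+s})-1\big)\Big(\frac XU\Big)^s .
$$
For $\theta=1$ the last two coefficients are strictly negative. For $\theta=0$ the first two are, and $X/U\leq1$. In either case $\EE(F(\rho X))-F(X)\leq-2cD(X)$ with $c>0$ independent of $K$. For $K$ large enough, this gives
$$
\EE\big(F(X_n)\,|\,\mathcal{F}_{n-1}\big)\;\leq\;F(X_{n-1})-c\,D(X_{n-1})\,.
$$
Hence $F(X_{n\wedge\tau})+c\sum_{\sigma\leq j<n\wedge\tau}D(X_j)$, $n\geq\sigma$, is a non-negative supermartingale. Optional stopping yields both claims, because $X_n/y_n\in[\alpha,\alpha^{-1}]$.
\hfill $\square$

\vspace{.2cm}

Now fix $\delta\leq\min(\alpha/4,1/K)$ so small that
\begin{equation}
\label{eq:delta}
C_1\delta\;\leq\;u/4\,,
\qquad
\vartheta\;:=\;\EE\big((\rho+C_1\delta/\alpha)^s\big)\;<\;1\,.
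\end{equation}
From here on, constants may depend on $K$ and $\delta$. The range of the chain is divided into four zones:
$$
\mbox{bottom }(0,KJ)\,,\qquad
\mbox{lower }[KJ,\delta]\,,\qquad
\mbox{middle }(\delta,K)\,,\qquad
\mbox{upper }[K,\delta/J]\,.
$$
The chain starts in the middle zone. For $J_*$ small enough, \eqref{eq:chain} shows that in one step it moves
\begin{itemize}
\item from the bottom zone to a value at most $CJ\leq\delta$,
\item from the lower zone to a value below $K$,
\item from the middle zone to a value at most $K':=K/\alpha+\alpha^{-2}+1\leq\delta/J$,
\item from the upper zone to a value at least $wK>\delta$.
\end{itemize}
Let a {\it stretch} be a maximal interval of times spent in one zone. Then every lower stretch begins either just after a bottom time, with a value at most $CJ$, or just after a middle time. Every upper stretch begins just after a middle time, with a value at most $K'$.

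\vspace{.2cm}

In the middle zone, the term $\varkappa_n/w-1$ in \eqref{eq:chain} is an upward push of order one, and it could conceivably prevent the chain from coming down again. This is ruled out by the optimality of $w$ in \eqref{eq:kappa}.

\begin{lemma}
\label{lem:middle}
For $J_*$ small enough and $N^{-1/\nu}\leq J\leq J_*$, the number $\mathcal{V}$ of middle times $n\leq N$ satisfies $\EE(\mathcal{V})\leq CNJ^\nu$.
\end{lemma}

\noindent {\bf Proof.} By \eqref{eq:max} there is $y_*\in(0,\delta)$ such that, from any value $y\leq y_*$, the conditional probability to visit the middle zone before the bottom zone is at most $\frac12$. Let $n$ be a middle time, $\zeta\in(0,u/4]$ and $\ell\in\mathbb{N}$. Consider the event that the next $\ell+1$ variables $\omega_x$ read by the chain are so close to $\omega_+$ that $\varkappa_{n+2},\ldots,\varkappa_{n+\ell+1}\leq w+\zeta$. It is independent of $\mathcal{F}_n$ and has a positive probability depending only on $\zeta$ and $\ell$. On this event, $y_{n+1}\leq K'$, and by \eqref{eq:delta} both lines of \eqref{eq:chain} give
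$$
y_j\;\leq\;(1-\tfrac u2)\,y_{j-1}\,+\,\zeta/w\,+\,C_1J(1+K')^2\,,
\qquad n+2\leq j\leq n+\ell+1\,,
$$
as long as $y_{j-1}\leq K'$. If $\zeta$ and $J_*$ are small and $\ell$ is large, the chain therefore stays below $K'$ and ends with $y_{n+\ell+1}\leq y_*$. Consequently, at every middle time there is a conditional probability at least $c>0$ that no more than $\ell$ further middle times occur before the next bottom time. By iteration, the number of middle times before the next bottom time has a geometric tail, and its conditional expectation is at most $C$.

Call a middle time {\it fresh} if it is $0$ or if there has been a bottom time since the preceding middle time. By the above, $\EE(\mathcal{V})$ is at most $C$ times the expected number of fresh times up to $N$. A positive fresh time is the upward exit from a lower stretch which began with a value at most $CJ$. There are at most $N$ such stretches, and by \eqref{eq:max} each exits upwards with conditional probability at most $CJ^\nu$. Thus $\EE(\mathcal{V})\leq C(1+NJ^\nu)$, and $NJ^\nu\geq1$ by assumption.
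\hfill $\square$

\vspace{.2cm}

\noindent {\bf Proof of Proposition~\ref{prop:chain}.} At most $\mathcal{V}$ upper stretches begin up to time $N$. By \eqref{eq:max}, each of them leads to a value above $v\geq K'$ with conditional probability at most $Cv^{-\nu}$. Together with Lemma~\ref{lem:middle}, this proves (i) for $v\geq K'$. For $v<K'$ the claim is trivial after enlarging $C$.

In the upper zone, the summands in \eqref{eq:occ} are at least $y_n^{\nu-s}\geq1$, so that each upper stretch has a bounded mean duration. Hence the number $\mathcal{D}$ of times $n\leq N$ with $\delta<y_n\leq\delta/J$ satisfies
\begin{equation}
\label{eq:dense}
\EE(\mathcal{D})\;\leq\;C\,\EE(\mathcal{V})\;\leq\;CNJ^\nu\,.
\end{equation}
For (ii), set $W_n=(b_ny_n^0)^s$ if $y_n\leq\delta$, and $W_n=0$ otherwise and after escape. If $y_{n-1}\leq\delta$, then $y^0_n\leq(\varkappa_n+C_1\delta)y_{n-1}^0$, and \eqref{eq:cobound} gives $W_n\leq(\varrho_n+C_1\delta/\alpha)^sW_{n-1}$. As $W_n$ is bounded,
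$$
\EE(W_n)\;\leq\;\vartheta\,\EE(W_{n-1})\,+\,C\,\PP(\delta<y_{n-1}\leq\delta/J)\,.
$$
Since $W_0=0$ and $\vartheta<1$, summation yields $\sum_{n\leq N}\EE(W_n)\leq C\,\EE(\mathcal{D})$. Now (ii) follows from $M^0(J)\leq\mathcal{D}+C\sum_{n\leq N}W_n$ and \eqref{eq:dense}.

For (iii), the bottom zone contributes at most $KJ(N+1)$ to $M(J)$, and the middle and upper zones at most $\mathcal{D}$. Adding \eqref{eq:occ} over all lower stretches beginning up to time $N$ gives
$$
\EE\Big(\sum_{n\leq N\,\mbox{\scriptsize lower}}\big(J^sy_n^{\nu-s}+y_n^{\nu+s}\big)\Big)\;\leq\;C\big(NJ^\nu+\EE(\mathcal{V})\big)\;\leq\;CNJ^\nu\,.
$$
In the lower zone, $J\leq y_n\leq1$. If $\nu<1$, then $\nu+s\leq1$ and hence $y_n\leq y_n^{\nu+s}$. If $\nu>1$, then $\nu-s\geq1$ and hence $y_n\leq J(y_n/J)^{\nu-s}=J^{1-\nu}J^sy_n^{\nu-s}$. In both cases, (iii) follows.
\hfill $\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
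\section{Upper bound on the mixing time}
\label{sec:upper}

The first step is to quantify what a single admissible current achieves.

\begin{lemma}
\label{lem:stage}
Let $J$ be admissible and suppose that $z(t_0)\leq e^AZ^*$ with $A\geq0$. Then
$$
z(t)\;\leq\;e^{1+C_2\overline{M}{}^0(J)}\,Z^*
\qquad\mbox{for all}\quad
t\;\geq\;t_0+\frac{A+C_2\overline{M}(J)}{uJ}\,.
$$
\end{lemma}

\noindent {\bf Proof.} With the functions of Lemma~\ref{lem:profiles}, set $\bar z(t)=g+e^{A-uJ(t-t_0)}\psi$. Then $\partial_t\bar z_x\geq L_x^{i(x)}\bar z$. Moreover, $\bar z\geq z$ holds at time $t_0$, and also at $x=0,N$ where $z=Z^*$. The comparison principle gives $z\leq\bar z$. For the stated times, $\bar z(t)\leq(e^{C_2\overline{M}{}^0(J)}+1)Z^*$.
\hfill $\square$

\vspace{.2cm}

Recall that $m=N-k$. Let $G_R$ be the set of configurations with no particle on the sites $x\leq m-R$ and no hole on the sites $x>m+R$.

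\begin{proposition}
\label{prop:sorted}
Let $\nu\in(0,\infty)\setminus\{1\}$ satisfy $\EE(\rho^\nu)\leq1$. For every $\epsilon>0$ there are $R$ and $C$ such that the following holds with $\PP$-probability at least $1-\epsilon$, for any given $N\geq C$ and $1\leq k\leq N/2$. For all initial configurations and all $t\geq C\,\mathcal{T}_\nu(N,k)$, one has $\bP(\eta(t)\in G_R)\geq\frac9{10}$.
\end{proposition}

\noindent {\bf Proof.} For a small constant $\gamma>0$, let us introduce the currents $J_0=\gamma N^{-1/(2\nu)}$ and
$$
J_i\;=\;\max\big(N^{-1/\nu},\tfrac12J_{i-1}\big)\quad\mbox{if }\nu<1\,,
\qquad
J_i\;=\;\max\big(N^{-1/\nu},J_{i-1}^\nu\big)\quad\mbox{if }\nu>1\,.
$$
The sequence ends at the first index $I$ with $J_I=N^{-1/\nu}$. For large $N$, all these currents lie in $[N^{-1/\nu},J_*]$, and each step except possibly the last one divides the current by at least $2$. By Proposition~\ref{prop:chain}(i), the probability that one of them is not admissible is at most $C\sum_iNJ_i^{2\nu}\leq C\gamma^{2\nu}$. Fix $\gamma$ such that this is at most $\epsilon/4$.

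Every initial configuration satisfies $z(0)\leq1\leq e^{A_0}Z^*$ with $A_0=k|\log w|$. Put $A_{i+1}=1+C_2\overline{M}{}^0(J_i)$. Applying Lemma~\ref{lem:stage} successively with $J_0,\ldots,J_I$ shows that, if all currents are admissible,
\begin{equation}
\label{eq:afterT}
z(t)\;\leq\;e^{A_{I+1}}Z^*
\qquad\mbox{for all}\quad
t\;\geq\;T\;:=\;\sum_{i=0}^I\frac{A_i+C_2\overline{M}(J_i)}{uJ_i}\,.
\end{equation}
Parts (ii) and (iii) of Proposition~\ref{prop:chain} imply $\EE(A_{I+1})\leq C$ and
$$
\EE(T)\;\leq\;C\,\frac{k}{J_0}\,+\,CN\sum_{i=1}^I\frac{J_{i-1}^\nu}{J_i}\,+\,CN\sum_{i=0}^IJ_i^{\min(1,\nu)-1}\,.
$$
If $\nu<1$, both sums are geometric and bounded by $CJ_I^{\nu-1}=CN^{1/\nu-1}$. If $\nu>1$, all summands are at most $1$, and $I\leq1+\log2/\log\nu$ because $J_0^{\nu^i}\leq N^{-\nu^i/(2\nu)}$. In both cases, $\EE(T)\leq C\,\mathcal{T}_\nu$.

By \eqref{eq:afterT}, only a bounded number of particles is typically left on the wrong side of $m$ at time $T$. It remains to bring them close to $m$. For $0\leq x\leq m$, set $f_x(t)=w^{-k}z_x(t)-1$. Since $h_x\leq k$,
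\begin{equation}
\label{eq:f}
f_x(t)\;\geq\;\tfrac uw\;\bP(h_x(t)<k)\,.
\end{equation}
Moreover, $\partial_tf_x\leq L_x^0f$ and $f_0=0$, and $f_x(t)\leq e^{A_{I+1}}$ for $t\geq T$. Consider the random walk generated by $L^0$, started at $x$ and absorbed at $0$ and $m$. Let $\phi_x$ be its probability to be absorbed at $m$, and $v_x$ its mean absorption time. The comparison principle on $\{0,\ldots,m\}$ and Markov's inequality give
\begin{equation}
\label{eq:last}
f_x(T+t)\;\leq\;e^{A_{I+1}}\big(\phi_x+v_x/t\big)\,,\qquad t>0\,.
\end{equation}
Let $Y_{m-n}=y_n$ be the left chain for the current $J_I$. Both lines of \eqref{eq:chain} imply $Y_x\geq\kappa_xY_{x+1}+C_1J_I$. Hence the non-negative function $\bar v_x=J_I^{-1}\sum_{j=1}^xY_j$ satisfies $L_x^0\bar v\leq-p_xC_1\leq-1$, so that
$$
\max_xv_x\;\leq\;\bar v_m\;\leq\;\big(\max_{n\leq N}y_n\big)\,\frac{M(J_I)}{J_I}\,.
$$
By Proposition~\ref{prop:chain}(i) and (iii), the first factor is bounded in probability and the second has mean at most $CN^{\max(1,1/\nu)}$. Next, $L^0_x\phi=0$ means $\phi_x-\phi_{x-1}=\kappa_x(\phi_{x+1}-\phi_x)$. Together with $\phi_0=0$ and $\phi_m-\phi_{m-1}\leq1$, this gives for $R<m$
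$$
\phi_{m-R}\;\leq\;\sum_{n\geq R}\;\prod_{j=1}^n\kappa_{m-j}\,,
\qquad
\EE(\phi_{m-R}^s)\;\leq\;C\sum_{n\geq R}\EE(\rho^s)^n\,,
$$
where \eqref{eq:cobound} was used. The last sum tends to $0$ as $R\to\infty$.

On $\{m,\ldots,N\}$ the same argument applies to $\widehat f_x=w^{x-N}z_x-1$. Indeed, $\widehat f_N=0$ and $\widehat f_x\geq\frac uw\,\bP(h_x<N-x)$, and the inequality with $L^1$ becomes $\partial_t\widehat f_x\leq p_x(\widehat f_{x+1}-\widehat f_x)+q_x(\widehat f_{x-1}-\widehat f_x)$. This is the mirror image of the above, and the right chain takes the place of the left one.

Outside of an event of probability $\epsilon/2$, all currents are admissible, $A_{I+1}\leq C$, and $T$ and all mean absorption times are at most $C\,\mathcal{T}_\nu$. Now choose $R$ so large that, outside of a further event of probability $\epsilon/2$, both $e^C\phi_{m-R}$ and its mirror image are at most $u/(40w)$. By \eqref{eq:f} and \eqref{eq:last}, each of the two conditions defining $G_R$ then fails with probability at most $\frac1{20}$, at all times beyond a constant multiple of $\mathcal{T}_\nu$. If $m-R\leq0$ or $m+R\geq N$, the corresponding condition is void.
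\hfill $\square$

\vspace{.2cm}

\noindent {\bf Proof of the upper bounds in Theorem~\ref{theo:mix}.} Take $\nu=\lambda$ if $\lambda\notin\{1,\infty\}$, and any $\nu\in(0,\lambda)\setminus\{1\}$ otherwise. From a configuration in $G_R$, one reaches $\eta^*$ by at most $R^2$ jumps to the right without leaving $G_R$. Each of them has rate at least $\alpha$, and the total jump rate in $G_R$ is at most $2R+1$. Thus the process is in $\eta^*$ one time unit later with a probability at least $c_R>0$ depending only on $R$ and $\alpha$. On the event of Proposition~\ref{prop:sorted}, it follows that $\bP(\eta(t_1)=\eta^*)\geq\frac9{10}c_R$ for $t_1=C\,\mathcal{T}_\nu+1$ and all initial configurations. By Doeblin's argument, the total variation distance to $\pi$ at time $jt_1$ is at most $(1-\frac9{10}c_R)^j$. Hence $\tmix\lesssim\mathcal{T}_\nu$.
\hfill $\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
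\section{Lower bound on the mixing time}
\label{sec:lower}

For two sites $a<b$, the height of the barrier between them is $H(a,b):=\sum_{x=a}^{b-1}\log\kappa_x$. The first lemma is a classical fact on random walks (see {\it e.g.} \cite{Igl}), and its short proof is included.

\begin{lemma}
\label{lem:barrier}
Let $\lambda<\infty$ and $\epsilon>0$. There is $c>0$ such that, for large $n$, a given interval of $n$ sites contains with probability at least $1-\epsilon$ two sites $a<b$ with $e^{H(a,b)}\geq c\,n^{1/\lambda}$.
\end{lemma}

\noindent {\bf Proof.} Up to a bounded error, $H(a,b)$ is an increment of the random walk $S_j$ with steps $\log\rho_x$. Let $S_0=0$ and let $\tau$ be the first time $j\geq1$ with $S_j\notin(0,H)$. Since $S_{j\wedge\tau}\geq\log\alpha$, Wald's identity shows that $\EE(\tau)\leq C_3:=\log\alpha/\EE(\log\rho)$ for every $H>0$. Optional stopping for $e^{\lambda S_j}$ gives
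$$
1\;\leq\;\EE\big(\min(1,\rho^\lambda)\big)\,+\,\alpha^{-\lambda}e^{\lambda H}\,\PP(S_\tau\geq H)\,,
$$
so that $\PP(S_\tau\geq H)\geq c'e^{-\lambda H}$ with $c'>0$. Restarting the walk at each exit produces independent attempts. The first $n'=\lfloor\epsilon(n-1)/(2C_3)\rfloor$ of them fit into the interval with probability at least $1-\epsilon/2$. They all fail with probability at most $\exp(-c'n'e^{-\lambda H})$, which is below $\epsilon/2$ if $e^{\lambda H}$ is a small multiple of $n$.
\hfill $\square$

\vspace{.2cm}

The second lemma expresses that a half-filled barrier limits the flow, a mechanism taken from \cite{TB,LY}. It only involves the clocks of the bonds $a-1,\ldots,b$, and therefore also applies to the two systems of Theorem~\ref{theo:current}.

\begin{lemma}
\label{lem:flux}
For interior sites $a<b$, one has $\bE(h_b(t))\leq h_{a-1}(0)+2t\,e^{-H(a,b)/2}$.
\end{lemma}

\noindent {\bf Proof.} Let $\bar\eta$ be the exclusion process on the closed segment $\{a,\ldots,b\}$, driven by the same clocks on the bonds $a,\ldots,b-1$. Start it from the product measure in which the site $x$ has occupation odds $\exp(\frac12H(a,b)-H(a,x))$, where $H(a,a)=0$. This measure is reversible. Hence at all times the events $\bar\eta_a=0$ and $\bar\eta_b=1$ each have probability at most $e^{-H(a,b)/2}$. Let $\Xi(t)$ count the right rings up to time $t$ which occur on the bond $a-1$ while $\bar\eta_a=0$, or on the bond $b$ while $\bar\eta_b=1$. These clocks have rates at most $1$ and are independent of $\bar\eta$, so that $\bE(\Xi(t))\leq2te^{-H(a,b)/2}$. With $\bar h_x=\sum_{x<y\leq b}\bar\eta_y$, let us verify that
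$$
h_x(t)\;\leq\;\bar h_x(t)+\Xi(t)+h_{a-1}(0)\,,\qquad a-1\leq x\leq b\,.
$$
This holds at $t=0$, and by \eqref{eq:clocks} it is preserved by rings on the bonds $a,\ldots,b-1$. Left rings on the two outer bonds can only lower $h$, and rings counted by $\Xi$ raise it by at most $1$. After an uncounted right ring on $a-1$, one has $h_{a-1}\leq h_a+1$ while $\bar h_{a-1}=\bar h_a+1$. After an uncounted right ring on $b$, one has $h_b\leq h_{b-1}$ while $\bar h_b=\bar h_{b-1}$. Thus the inequality persists, and $\bar h_b=0$ gives the claim.
\hfill $\square$

\vspace{.2cm}

\noindent {\bf Proof of the lower bounds in Theorem~\ref{theo:mix}.} Letting $t\to\infty$ in Proposition~\ref{prop:sorted} shows that $\pi(G_R)\geq\frac9{10}$ with $\PP$-probability at least $1-\epsilon$, for some $R=R(\epsilon)$. On this event, $\tmix\geq t$ whenever $\bP(\eta(t)\in G_R)\leq\frac12$ for the initial configuration occupying the sites $1,\ldots,k$. For large $N$, the leftmost particle of a configuration in $G_R$ lies beyond $N/3$. As it starts at $1$ and jumps to the right at a rate at most $1$, one obtains $N\lesssim\tmix$. This settles the case $\lambda=\infty$, so let us assume $\lambda<\infty$.

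The leftmost particle is never blocked from the left. It therefore stays to the left of, or at, a single free walker $\chi(t)$ on $\{1,\ldots,N\}$ that starts at $1$ and uses the same clocks. By Lemma~\ref{lem:barrier}, with probability at least $1-\epsilon$ there are $a<b\leq N/3$ with $e^{H(a,b)}\geq cN^{1/\lambda}$. The walker has to pass $a$ before reaching $b$. When it is started at $a$, reversibility gives $\bP(\chi(t')=b)\leq e^{-H(a,b)}$ for all $t'$. Once at $b$, it stays there for a unit of time with probability at least $e^{-1}$. Hence it reaches $b$ before time $t$ with probability at most $e(t+1)e^{-H(a,b)}$, which proves $N^{1/\lambda}\lesssim\tmix$.

Finally, with probability at least $1-\epsilon$ there is such a barrier with $N/2<a<b\leq3N/4$. Then $h_{a-1}(0)=0$. Every configuration in $G_R$ has $h_b\geq k/3$ for large $N$. Indeed, $h_b=k$ if $b\leq m-R$. Otherwise $k>N/4-R$, and $h_b\geq\min(N-b,k-R)\geq N/5$. By Lemma~\ref{lem:flux},
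$$
\bP(\eta(t)\in G_R)\;\leq\;\frac{6t}{k}\,e^{-H(a,b)/2}\,,
$$
which proves $kN^{1/(2\lambda)}\lesssim\tmix$. The three bounds together give $\mathcal{T}_\lambda\lesssim\tmix$. The limit \eqref{eq:conj} follows from the upper and lower bounds, upon letting $\nu\uparrow\lambda$ if $\lambda\in\{1,\infty\}$.
\hfill $\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Modifications for the currents}

This section proves Theorem~\ref{theo:current}. Only parts (i) and (ii) of Proposition~\ref{prop:chain} are used, with $\nu=\lambda$, so that $\lambda=1$ is included. Throughout, $J=\gamma N^{-1/(2\lambda)}$, and each chain escapes up to time $N$ with probability at most $C\gamma^{2\lambda}$.

\vspace{.2cm}

For the open segment, let $h_x(t)$, $0\leq x\leq N$, be the initial number of particles to the right of $x$ plus the net number of jumps across the bond $x$ up to time $t$. Then $h_{x-1}-h_x=\eta_x$ as before, and $\mathcal{J}_N=\lim_{t\to\infty}\bE(h_x(t))/t$ for every $x$. Lemmata~\ref{lem:barrier} and~\ref{lem:flux} give $\mathcal{J}_N\lesssim N^{-1/(2\lambda)}$. For the converse, Lemma~\ref{lem:ineq} still holds on the inner bonds, and on the outer bonds one has the identities
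$$
\partial_tz_0\;=\;p_0(wz_1-z_0)\,,
\qquad
\partial_tz_N\;=\;p_N(z_{N-1}-z_N)\,.
$$
Run the left chain from $m=N$ and suppose that it does not escape. Let $\psi$ be the profile \eqref{eq:profile} with $Y_{N-n}=y_n$. As in Lemma~\ref{lem:profiles}, $L_x^{i(x)}\psi\leq-uJ\psi_x$ on the inner bonds. Because $J(1+Y_1)\leq\alpha/2$ and $Y_N\geq1$, one also has
$$
p_0(w\psi_1-\psi_0)\;=\;-\frac{u\,p_0\,\psi_0}{1+wY_1}\;\leq\;-uJ\psi_0\,,
\qquad
p_N(\psi_{N-1}-\psi_N)\;=\;-\frac{u\,p_NY_N\,\psi_N}{1+Y_N}\;\leq\;-uJ\psi_N\,.
$$
Normalize $\psi$ so that $\psi\geq z(0)$. The comparison principle, now for all $N+1$ equations, gives $z(t)\leq e^{-uJt}\psi$. By Jensen's inequality, $w^{\bE(h_0(t))}\leq z_0(t)$, and therefore $\mathcal{J}_N\geq uJ/|\log w|$. Since $\gamma$ can be chosen arbitrarily small, this proves $N^{-1/(2\lambda)}\lesssim\mathcal{J}_N$.

\vspace{.2cm}

For the process on $\mathbb{Z}$, the height $h_x=\sum_{y>x}\eta_y$ is finite, $Q(t)=\bE(h_0(t))$, and $h_x(t)\geq h_x(0)=\max(-x,0)$. Let $n=\lceil t^{2\lambda/(2\lambda+1)}\rceil$. By Lemma~\ref{lem:barrier}, with probability at least $1-\epsilon$ there is a barrier in $\{1,\ldots,n\}$ with $e^{H(a,b)}\geq cn^{1/\lambda}$. Then $h_0\leq n+h_b$ and Lemma~\ref{lem:flux} give $Q(t)\leq n+Ctn^{-1/(2\lambda)}\leq Cn$.

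For the lower bound, freeze the heights at $\pm k$ at their initial values. By the monotonicity of \eqref{eq:clocks}, this can only lower $h_0$. The result is the closed system with $k$ particles on $N=2k$ sites, in which the origin plays the role of $m$. Suppose that $J$ is admissible. Since $\overline{M}(J)\leq2(N+1)$, Lemma~\ref{lem:stage} with $A=k|\log w|$ and Jensen's inequality give
$$
Q(t)\;\geq\;k-\frac{1+C_2\overline{M}{}^0(J)}{|\log w|}
\qquad\mbox{for all}\quad
t\;\geq\;\frac{C}{\gamma}\,k^{1+\frac1{2\lambda}}\,.
$$
By Proposition~\ref{prop:chain}(ii), $\EE(\overline{M}{}^0(J))\leq C\sqrt{k}$, so that the r.h.s. exceeds $k/2$ with probability tending to $1$. Taking the largest $k$ allowed by the condition on $t$ shows $t^{2\lambda/(2\lambda+1)}\lesssim Q(t)$, and completes the proof of Theorem~\ref{theo:current}.

\vspace{.2cm}

\noindent {\bf Remark:} In the physics literature the disorder is often attached to the bonds, so that the pairs $(p_x,q_x)\in[\alpha,1]^2$ are i.i.d. Both theorems hold for this model, with $\rho=q_x/p_x$. One takes $w$ to be the essential infimum of $\rho$ and $b_n=1$, and lets $\mathcal{F}_n$ be generated by the first $n$ bonds read by the chain. Apart from the values of some constants, the proofs are the same.
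\hfill $\diamond$

\end{document}
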